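\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}
\newtheorem*{Theorem*}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}
\newcommand\dfn{\bf}
\newcommand\E{{\mathbb E}}
\newcommand\R{{\mathbb R}}
\newcommand\HH{{\mathbb H}}
\newcommand\N{{\mathcal N}}
\newcommand\Q{{\mathcal Q}}

\begin{document}
\title{The scaling limit of the Brauer loop model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The {\dfn Brauer loop model} is a random tiling of the plane by curves that
may cross. Its connection probabilities on a cylinder are proportional to
the degrees of the components of the Brauer loop scheme of
[Knutson--Zinn-Justin '05]. It has been predicted to lie in a ``Goldstone
phase'', with Brownian curves and logarithmic corrections.

We prove that the curves entering a half-plane, rescaled by $1/L$ and given
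mass $2\pi/\log L$ each, converge to the Brownian excursion measure. In
particular their scaling limit is conformally invariant. The proof rests on
two exact properties of link patterns: a Ward identity, which we derive from
Whitney's formula for the turning of a plane curve, and monotonicity under
uncrossing.
\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

\subsection{The model and its rays}

Divide the plane into unit squares, called {\dfn tiles}. In each tile,
independently, join the midpoints of the four edges in pairs. The two ways
of doing this with quarter circles have probability $4/9$ each, and the
crossing of two straight segments has probability $1/9$. These are the
coefficients of the matrix $\check R(1/2)$ of \cite{KZJ}. The result is the
$O(1)$ Brauer loop model of \cite{MNR}. It is also the Lorentz mirror model
\cite{RC} with mirror density $8/9$.

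The {\dfn legs} of a union of tiles are the midpoints of its boundary edges.
The {\dfn ray} of a leg is the curve followed from that leg until it leaves
the domain. Its two ends form a {\dfn chord}, and the chords form the
{\dfn link pattern} $\pi$. On a half-infinite cylinder, $\pi$ has the
stationary law of the Markov process of \cite{dGN}; see \cite{DFZJ}. The main
theorem of \cite{KZJ} is that its probabilities are proportional to the
degrees of the components $E_\pi$ of the Brauer loop scheme. Our subject is
what the rays look like from far away.

\subsection{Brownian excursions}

We consider curves up to increasing reparametrization, with the uniform
metric. Let $P_z$ be the law of Brownian motion from $z$, stopped on leaving
the upper half-plane $\HH$. The {\dfn Brownian excursion measure} is
$$ \N=\int_\R \N_x\,dx,\qquad
   \N_x=\lim_{\epsilon\to0}\epsilon^{-1}P_{x+i\epsilon}. $$
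Its endpoints have density $1/\pi(x-y)^2$, and $\N_x$ gives mass $1$ to the
curves reaching height $1$. The same construction works in other domains, and
is conformally invariant \cite[chapter 5]{La}.

Our main result (theorem \ref{thm:main}) is the following.

\begin{Theorem*}
Let $\gamma_i$ be the ray of the leg $i$ of $\HH$. Let $\Phi$ be a bounded
continuous function on curves. Assume that for some $\epsilon>0$ it vanishes
on curves that have diameter less than $\epsilon$ or start outside
$[-1/\epsilon,1/\epsilon]$. Then as $L\to\infty$,
$$ \frac{2\pi}{\log L}\sum_i\Phi(\gamma_i/L)\longrightarrow\int\Phi\,d\N $$
in probability and in $L^1$.
\end{Theorem*}

\begin{Corollary}
The ray of a given leg of $\HH$ reaches height $L$ with probability
$(1+o(1))\log L/2\pi L$. Conditioned to do so, and rescaled by $1/L$, it
converges in law to a Brownian excursion conditioned to reach height $1$.
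\end{Corollary}

\begin{proof}
Take expectations in the theorem and use translation invariance.
\end{proof}

\begin{Corollary}
Let $D\subseteq\HH$ be a Jordan domain that coincides with $\HH$ near a closed
interval $I\subset\R$. The rescaled rays from $I$, stopped on leaving $D$,
converge in the same sense to the conformally invariant excursion measure of
$D$, restricted to curves starting in $I$.
\end{Corollary}

\begin{proof}
Stopping on leaving $D$ is continuous at $\N$-almost every such curve.
\end{proof}

\subsection{Earlier work}

Martins, Nienhuis and Rietman \cite{MNR} studied the model by Bethe Ansatz,
and found evidence that its exponents vanish up to logarithms. Jacobsen, Read
and Saleur \cite{JRS} explained this by a Goldstone phase of a supersymmetric
sigma model, in which long curves should be essentially Brownian. Nahum,
Serna, Somoza and Ortu\~no \cite{NSSO} developed this picture, including the
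growth $(\log L)/2\pi$ of the number of spanning curves. These arguments are
not rigorous. For recent simulations see \cite{GH}.

The rigorous results we know for the planar mirror model hold at general
densities and are much coarser. Kozma and Sidoravicius \cite{KS} showed that a
ray travels distance $n$ with probability at least $1/(2n+1)$, and Li
\cite{Li} bounded the localization length on a cylinder polynomially.
Diffusive behavior over long times is proved in \cite{EGH} for small density
in high dimension.

Our theorem concerns the integrable weights only. It says nothing about the
time parametrization of rays, or about whether all curves in the full plane
close up.

\subsection{Method and conventions}

Section \ref{sec:exact} proves the two exact properties. The Ward identity is
a form of Yangian symmetry, that is, conservation of the nonlocal charges of
\cite{Lu,Be}. Its proof by turning numbers is in the spirit of parafermionic
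observables \cite{DCS,IWWZJ}. The uncrossing inequality is a relative of
Fomin's total positivity theorem \cite{Fo}.

We then use the Ward identity as loop equations are used for random matrices.
Section \ref{sec:bounds} extracts a priori bounds, and section
\ref{sec:limits} passes to the limit. Sections \ref{sec:flat} and
\ref{sec:poisson} show that in a half-plane or a quadrant, the limit of the
link pattern is the Poisson kernel. Section \ref{sec:curves} turns the
uncrossing inequality into a Markov property, which together with these two
kernels determines the curves.

Throughout, $c$ and $C$ are positive constants that may change from line to
line, and lengths are rounded to integers when necessary. The {\dfn floor} of
a domain is its bottom side. A chord with ends $x<y$ on a line {\dfn covers}
the points and intervals between them. A ray {\dfn travels} $r$ if it reaches
sup-norm distance $r$ from its start.

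\section{Two exact properties of link patterns}\label{sec:exact}

In this section the domain is a rectangle. Number its legs counterclockwise
from a corner. Let $\theta_i$ be $0,\frac14,\frac12,\frac34$ on the successive
sides, and for $i<j$ put $b_{ij}=\frac12-\theta_j+\theta_i$.

A {\dfn crossing} of $\pi$ is a pair of chords $\{x_1,x_3\},\{x_2,x_4\}$ with
$x_1<x_2<x_3<x_4$. We write $\sum_\times$ for a sum over crossings. Each has
two {\dfn uncrossings}: $\pi'$, with chords $\{x_1,x_2\},\{x_3,x_4\}$, and
$\pi''$, with chords $\{x_1,x_4\},\{x_2,x_3\}$. Inside such sums $F_{12}$
means $F(x_1,x_2)$, and so on.

\subsection{The Ward identity}

\begin{Proposition}\label{prop:ward}
For any antisymmetric function $F$ of two legs and any function $G$ of $\pi$,
\begin{equation}\label{eq:ward}
\E\Big[G(\pi)\!\sum_{\text{\rm chords }i<j}\! b_{ij}F(i,j)\Big]
=\E\sum_\times\big[G(\pi')(F_{12}+F_{34})+G(\pi'')(F_{23}+F_{41})\big].
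\end{equation}
\end{Proposition}

\begin{proof}
Fix a leg $i$, with ray $\alpha$ ending at $j$. Continue the numbering
periodically, with $\theta$ increasing by $1$ per period, so that $j$ is in
the period following $i$. By Whitney's formula \cite{Wh}, the total turning
of $\alpha$, in full turns, is $\theta_j-\theta_i-\frac12$ plus the signed
number of its self-intersections. The sign is $+$ when the second passage goes
from the left of the first to its right. So
$\theta_j-\theta_i-\frac12=\sum_{\rm tiles}\tau$, where $\tau$ is the turning
of $\alpha$ in the tile minus the sign of its self-intersection there, if any.

Let $H$ be a function of $\pi$. Condition on all tiles but one, and assume
that $\alpha$ reaches this one. Either two or four of its edges lead to legs.

If two do, the other two are joined outside the tile, and $\pi$ does not
depend on the tile. When the two edges are opposite, $\tau=0$ for all three
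choices. Otherwise say $\alpha$ first enters at the west and last leaves at
the south. It turns right once, turns left twice, or crosses itself
positively. So $\tau$ has mean
$-\frac14\cdot\frac49+\frac12\cdot\frac49-\frac19=0$.

If four do, $\tau H$ has mean
$\frac14\cdot\frac49(H_{\rm left}-H_{\rm right})$, where the subscript is the
direction in which $\alpha$ turns. The coefficient $\frac19$ is the
probability of the crossing tile. Hence $\E[(\theta_j-\theta_i-\frac12)H]$ is
the mean of $\sum(H_{\rm left}-H_{\rm right})$, summed over the points where
$\alpha$ intersects another ray. Intersections with the same ray in opposite
directions cancel. What remains is
$$ \E\big[(\theta_j-\theta_i-\tfrac12)H\big]
 =\E\sum_{\text{chords }\{k,l\}:\ i<k<j<l}
 \big(H(\pi^{il|jk})-H(\pi^{ik|jl})\big), $$
where the superscript lists the two new chords. Take $H=G(\pi)F(i,\pi(i))$, sum
over $i$, and divide by $-2$.
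\end{proof}

For a function $f$ on legs, put
$W_f=\sum_{\text{chords }i<j}b_{ij}(f_j-f_i)$. Write $W_I$ when $f$ is the
indicator of an arc $I$. Taking $F(i,j)=f_j-f_i$ gives
\begin{equation}\label{eq:stein}
\E[W_f\,G]=\E\sum_\times(f_2-f_1+f_4-f_3)\,\big(G(\pi')-G(\pi'')\big).
\end{equation}

\subsection{Uncrossing}

\begin{Proposition}\label{prop:uncross}
A link pattern is at most as probable as each of its uncrossings.
\end{Proposition}

\begin{proof}
We may sample a tile by declaring it {\dfn free} with probability $1/3$, and
then choosing uniformly among all three pairings. Otherwise we choose
uniformly between the two noncrossing ones. Condition on the tiles that are
not free.

By symmetry it is enough to compare $\pi$ with $\pi''$. In both, the two rays
concerned can be oriented from $\{x_1,x_2\}$ to $\{x_3,x_4\}$. Condition on the
set of oriented edge passages that they use, and on all other curves. A free
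tile that they use twice has two entrances and two exits, which can be matched
in two ways. The conditional law is uniform on the choices that create no
closed loop.

Let $h(e)$ be the conditional probability that the passage $e$ leads to
$x_3$. At such a tile, $h$ at each entrance is the average of $h$ at the two
exits. Indeed, given the other choices, either both matchings are allowed and
equally likely, or one closes a loop, in which case both exits lead to the
same leg. So $h$ is harmonic on a directed graph whose vertices are these
tiles. This graph is planar, and from every edge one can reach $x_3$ or $x_4$.

We have $h(x_1)+h(x_2)=1$ and must show $h(x_1)\le h(x_2)$. We may assume
$h(x_1)>0$. By the maximum principle there is a path from $x_1$ to $x_3$ on
which $h\ge h(x_1)$, and one from $x_2$ to $x_4$ on which $h\le h(x_2)$. By
planarity they enter a common vertex, where they have the same value of $h$.
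\end{proof}

\section{A priori bounds}\label{sec:bounds}

Let $V_h(s)$ be the number of chords of the strip $\R\times[0,h]$ that have
both ends on the floor and cover $s$. Our normalization will be the
increasing function
$$ v(h):=\sqrt{\E V_h(0)}. $$
Let $Y_r$ be the number of legs of $\HH$ in $[0,r]$ whose rays travel $r$, and
put $a(r)=\|Y_r\|_2$. Note that $a(kr)\le k\,a(r)$.

\subsection{Rectangles and tubes}

A column of alternating noncrossing tiles lets no curve through. So strips and
half-strips are limits of long rectangles, and their distant parts are
asymptotically independent.

\begin{Lemma}\label{lem:rect}
Consider a rectangle of height $h$ and any width.
\begin{enumerate}
\item[(a)] The mean number of chords joining two given adjacent sides is at
most $2v(h)^2$.
\item[(b)] Cut the boundary at three points, each a corner or on the floor.
The mean number of crossings meeting all three arcs is at most $Cv(h)^2$.
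\item[(c)] For an interval $I$ of the floor, $\E W_I^2\le Cv(h)^2$.
\end{enumerate}
Consequently ${\rm Var}\,V_h(0)\le Cv(h)^2$.
\end{Lemma}

\begin{proof}
(a) Let $I$ run along the floor from the left corner to $s$. By
(\ref{eq:stein}), $\E W_I=0$. As the width tends to infinity, this says that
the mean number of chords from $I$ to the left side is twice the mean number
of floor chords covering $s$. Chords from the floor to the left side persist
when the rectangle is lengthened, so (a) follows.

(b) Call the arcs $A_1,A_2,A_3$ in order. Let $F$ be antisymmetric, equal to
$1$ on $A_k\times A_{k+1}$ (indices mod $3$) and $0$ on $A_k\times A_k$. Let
$G=1$. The right side of (\ref{eq:ward}) is three times the mean in question.
The left side involves only chords joining adjacent sides and floor chords
covering a cut.

(c) Take $G=W_I$ in (\ref{eq:stein}). A crossing contributes a bounded amount.
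It contributes nothing unless one chord has exactly one end in $I$, and the
other has its ends outside $I$ and separated there by a corner. Now use (b).

In the strip $W_{[s,t]}=\frac12(V_h(s)-V_h(t))$, and we let $t\to\infty$ to
get the last statement.
\end{proof}

\begin{Lemma}\label{lem:tube}
Let $T(w,\ell)$ be the number of chords of a $w\times\ell$ rectangle that join
its two sides of length $w$. For $\ell\ge w$,
$$ \|T(w,\ell)\|_2\le Cv(w)+Ce^{-c\ell/w}a(w). $$
\end{Lemma}

\begin{proof}
In a square of side $w$, every left-right chord crosses every top-bottom
chord. By lemma \ref{lem:rect}(b) and symmetry, $T(w,w)\le Cv(w)$ with
probability at least $1/3$. Now $T(w,\ell)$ is at most the minimum of
$\lfloor\ell/w\rfloor$ independent copies of $T(w,w)$, and $T(w,w)\le Y_w$.
\end{proof}

A {\dfn layer} is the region of $\HH$ between two half-squares of radii $\rho$
and $\rho+w$, with the same center on the floor. The number of curves
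traversing a layer depends only on its tiles. It is at most a sum of
$O(1+\rho/w)$ rotated and translated copies of $Y_w$, with finite range of
dependence. For example, a curve that reaches the outer right side travels $w$
after its last visit to the line containing the inner right side.

\subsection{The number of long rays}

\begin{Proposition}\label{prop:apriori}
We have $v(r)\to\infty$ and $v(2r)\le v(r)+C$. For every $\lambda$,
$\sup_r\E\exp(\lambda Y_r/v(r))<\infty$.
\end{Proposition}

\begin{proof}
The first three steps show that $a(r)\le Cv(r)$.

{\em Step 1.} For a sufficiently large power of two $M$,
\begin{equation}\label{eq:step1}
a(r)\le C\big(v(r)+v(r)^2-v(r/M^2)^2\big)+\tfrac12a(r/M^2).
\end{equation}
Put $w=r/M$ and $w'=w/M$. A ray from $[w,2w]$ that travels $r$ leaves the
rectangle $[0,3w]\times[0,r]$ by the top, left or right. At most $T(3w,r)$
leave by the top.

Those leaving by the left are among the $n$ chords of the half-strip
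$[0,\infty)\times[0,r]$ that join $[w,2w]$ to its left side. If $V'$ counts
covering floor chords of the half-strip, then
$$ n=4W_{[w,2w]}+2V'(2w)-2V'(w). $$
Here $V'(2w)\le V_r(2w)$ and $V'(w)\ge V_{w'}(w)-T(w',w)$. So by lemma
\ref{lem:rect},
$$ \|n\|_2\le Cv(r)+2\big(v(r)^2-v(w')^2\big)+2\|T(w',w)\|_2. $$
The right side is treated symmetrically. Sum over the $M$ intervals making up
$[0,r]$, and apply lemma \ref{lem:tube}, to get (\ref{eq:step1}).

{\em Step 2.} Given $h/h'>1$ and $\delta>0$, there are $k$ and $C'$ such that
for large $h$,
\begin{equation}\label{eq:step2}
v(h)^2-v(h')^2\le C\max_{2^{-k}h'\le r\le h'}a(r)+\delta\,a(h)+C'v(h),
\end{equation}
where $C$ is absolute. Let $N(J)$ count the floor chords of the strip of
height $h$ that cover an interval $J$. By lemma \ref{lem:tube}, if $|J_0|$ is a
large multiple of $h$, then $\E N(J_0)\le Cv(h)+\delta a(h)/8$.

Bisect $J_0$ repeatedly, down to length $2^{-k}h'$. If $J$ has halves
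$J_1,J_2$, every chord counted by $N(J_1)-N(J)$ crosses every chord counted by
$N(J_2)-N(J)$. By lemma \ref{lem:rect}(b), the smaller of these two numbers has
mean at most $Cv(h)$. The number of intervals is bounded. So with probability
at least $3/4$, some smallest interval $J$ has
$N(J)\le\delta a(h)+C'v(h)$, and at its left end
$$ V_h-V_{h'}\ge v(h)^2-v(h')^2-C'v(h). $$

The rays counted here reach height $h'$, and all but $N(J)$ of them end in $J$.
Those traverse $k$ disjoint layers around $J$, with dyadic radii. For $C$
large, each layer is traversed more than $C\max a(r)$ times with probability
at most $1/8$. The probability that this happens in all $k$ layers, for some
$J$, is $O(2^k8^{-k})$. For large $k$ this is less than $1/4$, which proves
(\ref{eq:step2}).

{\em Step 3.} Suppose $a/v$ is unbounded. Among powers of $M^2$, choose
$r_n\to\infty$ with $a(r_n)/v(r_n)\to\infty$ and
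$a(r_n)=\max_{r\le r_n}a(r)$. Put $r_{n,j}=r_n/M^{2j}$. Along a subsequence,
the limits
$$ \alpha_j=\lim_n\frac{a(r_{n,j})}{a(r_n)}\le1,\qquad
   c_j=\lim_n\frac{v(r_{n,j})^2-v(r_{n,j+1})^2}{a(r_n)} $$
exist. Steps 1 and 2 give
$$ \alpha_j\le Cc_j+\tfrac12\alpha_{j+1},\qquad
   \sum_{i<j}c_i\le C\sup_{i\ge j}\alpha_i. $$
By the second inequality $c_j\to0$, so by the first $\alpha_j\to0$. By the
second again all $c_j$ vanish. Then $\alpha_0=0$, whereas $\alpha_0=1$.

{\em Step 4.} A ray counted by $V_{2r}(0)-V_r(0)$ either has an end in $[-r,0]$
and travels $r$, or traverses the strip $-r<x<0$ below height $2r$. So
$v(2r)^2-v(r)^2\le3a(r)\le Cv(r)$. Hence $v(2r)\le v(r)+C$. In particular
$a(r)/r\to0$, and all rays of $\HH$ are finite.

If $v$ were bounded, finitely many chords of $\HH$ would cover $0$. Their
parity would be a function of the tiles that changes under translation by $1$
and is invariant under translation by $2$. This contradicts ergodicity.
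(Parity is used in a similar way in \cite{KS}.)

Finally, let $k\le r$. The rays from each third of $[0,r]$ that travel $r$
traverse $ck$ disjoint layers of width $r/k$. By Chebyshev's inequality, each
layer is traversed more than $Ckv(r)$ times with probability at most $C/k$.
So $Y_r>Ckv(r)$ has probability at most $3(C/k)^{ck}$. As $Y_r\le r$, the
exponential bounds follow.
\end{proof}

Let $N(J;d)$ be the number of rays from a straight boundary interval $J$ that
travel $d\ge|J|$. Since $Y_d$ dominates a sum of $d/|J|$ translates of this
variable,
\begin{equation}\label{eq:basic}
\|N(J;d)\|_p\le C_p\,v(d)\,(|J|/d)^{1/p}.
\end{equation}
This holds in all the domains we use, because they are convex: a ray in such a
domain is an initial part of a ray in a half-plane.

\section{Limits in the half-plane and the quadrant}\label{sec:limits}

\subsection{Limit laws}

A {\dfn wedge} is $\HH$ or the quadrant $\HH_+=\{x>0,\,y>0\}$. We identify its
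boundary with $\R$; for $\HH_+$, the point $x<0$ stands for $i|x|$. Chords
covering $0$ have weight $b=\gamma$, where $\gamma=\frac12$ for $\HH$ and
$\gamma=\frac14$ for $\HH_+$. All other chords have $b=\frac12$.

From now on we rescale lengths by $1/L$, and write $v=v(L)$. The
{\dfn chord measure} $m$ puts mass $1/v$ on each chord. We write $m(A,B)$ for
the mass joining $A$ to $B$, and $w_f=W_f/v$.

It is convenient to let $L$ be random, independent of the tiles, and tending to
infinity in probability. A {\dfn limit law} is any resulting subsequential
limit of the joint law of the chord measures of $\HH_+$ and of the two
half-planes that contain it and share a side with it. Tightness, for the vague
topology on $\{x<y\}$, follows from (\ref{eq:basic}). We pass to further
subsequences freely, so that other bounded quantities converge too.

Since $v(\lambda L)/v(L)\to1$, dilates of limit laws are limit laws. The
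{\dfn ends} of a limit law are the limit points, as $T\to\infty$, of the
averages of its dilates by $e^t$, over $t\in[0,T]$ or over $t\in[-T,0]$. They
are limit laws, and they are {\dfn invariant} under dilation. Several
statements below are proved first for invariant laws, and then in general by
using the ends.

\begin{Lemma}\label{lem:tails}
Cut the boundary of a wedge at three points, one of which may be $\infty$. The
number of crossings meeting all three arcs, divided by $v^2$, has bounded
moments. The contribution of crossings in which a chord is shorter than
$\epsilon$, or a ray travels $1/\epsilon$, tends to $0$ with $\epsilon$ in
every $L^p$. As $L\to\infty$, the bounds are unchanged by translating or
dilating the three points.
\end{Lemma}

\begin{proof}
Let the two chords have lengths about $d\le d'$. Each covers a finite cut, so
the longer has an end within $O(d)$ of a cut. Moreover $d'\ge c$, and one of
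the four ends lies in a bounded arc. By (\ref{eq:basic}) and H\"older's
inequality, these crossings contribute at most
$C(\min(d,1)/d')^{1/2p}\log^2(2+d')$ in $L^p$. This is summable over dyadic
$d\le d'$. For fixed $d,d'$, rays that travel far are rare by
(\ref{eq:basic}).
\end{proof}

By (\ref{eq:basic}) again, crossings with an end in a given short interval are
negligible in these counts. So are those containing a chord whose ends are at
very different distances from $0$. Every sum over crossings below is bounded
by such counts, or by products of masses $m(A,B)$ with $A,B$ separated. We use
this without further comment to exchange limits. In particular the identities
of section \ref{sec:exact} pass from rectangles of size $R$ to wedges: terms
involving the far sides are bounded by a negative power of $R$ times a power
of $\log R$.

Call $f$ {\dfn admissible} if it is Lipschitz with compact support and, in the
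case of $\HH_+$, constant near $0$. Define $w_f^\epsilon$ like $w_f$, but with
$f(y)-f(x)$ replaced by $f(\max(x,y-\epsilon))-f(x)$ for the chords $x<y$
that have both ends on one straight side.

\begin{Lemma}\label{lem:uv}
For admissible $f$, the moments of $w_f$ are bounded, and
$\|w_f-w_f^\epsilon\|_p\le C\sqrt\epsilon+o(1)$. So in a limit law $w_f$ is a
function of $m$. If $f$ is supported on one straight side, then in the limit
$\|w_f\|_2\le C\int|f'|$, with $C$ absolute.
\end{Lemma}

\begin{proof}
Sort the rays by the dyadic distance $d$ that they travel. For small $d$, their
contribution to $w_f-w_f^\epsilon$ is a sum of $O(1/d)$ variables with finite
range of dependence. Each is at most $C\min(\epsilon,d)$ times a copy of
$Y_{dL}/v$. The centered sum has $L^p$ norm at most
$C\min(\epsilon,d)d^{-1/2}$, and these bounds add up to $C\sqrt\epsilon$. The
means cancel by translation and rotation invariance, as $\int f'=0$. The
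remaining rays contribute $O(\epsilon)$.

For the last claim, write $f$ as an integral of indicators of intervals. Apply
lemma \ref{lem:rect}(c) in a rectangle of size $RL$, and let $L$ and then $R$
tend to infinity.
\end{proof}

For $s>0$, the crossings that meet all three of $(-\infty,0)$, $(0,s)$,
$(s,\infty)$ are of three kinds. Let $Q_1(s),Q_2(s),Q_3(s)$ be their numbers
divided by $v^2$:
$$ Q_1:\ x_1<0<x_2<s<x_3,\qquad Q_2:\ x_1<0<x_2<x_3<s<x_4, $$
$$ Q_3:\ x_2<0<x_3<s<x_4. $$

\begin{Lemma}\label{lem:half}
Let $G$ be a bounded Lipschitz function of finitely many masses $m(A,B)$,
where $A,B$ are arcs at positive distance, one of them bounded. Then
$\E[(Q_1+Q_2+Q_3-\frac12)G]\to0$.
\end{Lemma}

\begin{proof}
In (\ref{eq:ward}) let $F(x,y)=1$ for $0<x<s<y$, and $0$ for other $x<y$. The
sum on the left is $\frac12V_L(sL)+O(v)=\frac12v^2+O(v)$ in $L^2$, by
(\ref{eq:basic}) and lemma \ref{lem:rect}. On the right,
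$F_{12}+F_{23}+F_{34}+F_{41}$ is the indicator that the crossing meets all
three arcs.

An uncrossing changes $m(A,B)$ by $O(1/v)$. It does not change it at all
unless both chords join $A$ to $B$, or the crossing meets $A$, $B$ and a third
arc. So replacing $G(\pi')$ and $G(\pi'')$ by $G(\pi)$ costs $O(v)$.
\end{proof}

\subsection{Regularity}

We say that $\HH$ is {\dfn flat} in a limit law if its variables $w_f$ all
vanish. Informally, all points are then covered by the same (infinite) mass of
chords. We assume this for the rest of the section, and prove it in the next.

\begin{Lemma}\label{lem:regular}
Fix an interval $J_0$. For a dyadic subinterval $J$ of generation $n$, let
$N(J)$ be the mass of chords of $\HH$ covering $J$ but not $J_0$. There are
random variables $a_n\ge cn-C$ and $Z_J\ge0$ such that
$$ |N(J)-a_n|\le Z_J+Z_{J_0},\qquad
   \sup_J\E e^{\lambda Z_J}<\infty\ \hbox{ for all }\lambda. $$
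In both wedges, almost surely every point $x\ne0$ is covered by an infinite
mass of short chords, and no point is an end of a positive mass of chords.
\end{Lemma}

\begin{proof}
On the lattice, let $D_J$ be the average over $s\in J$ of the mass of chords
covering $s$ but not $J$. If $f'=1_J/|J|-1_{J_0}/|J_0|$, then
$2w_f=N(J)+D_J-D_{J_0}$. So we take the limits of
$$ a_n=\E[D_{J_0}-D_J\mid L],\qquad Z_J=\big|D_J-\E[D_J\mid L]\big|. $$
The rays that travel about $2^{-k}|J|$ contribute to $D_J$ an average of $2^k$
variables with finite range of dependence and bounded exponential moments.
Those that travel farther than $|J|$ contribute one such variable. H\"older's
inequality, with exponents proportional to $2^{k/2}$, gives the bound on $Z_J$.

By lemmas \ref{lem:tails} and \ref{lem:half}, for some $\epsilon$ the mass of
chords in $[-1/\epsilon,1/\epsilon]$ longer than $\epsilon$ has second moment
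at least $1/4$. Its fourth moment is bounded, so its mean is at least $c$. This
holds at every scale and position. Hence $a_n\ge cn-C$.

By Borel--Cantelli, $\max_JZ_J=o(n)$. The same holds for the mass of chords
that end in $J$ and are longer than $|J|/2$. So for every $x$ inside $J_0$, the
interval $[x-2^{-n},x+2^{-n}]$ is covered by a mass at least $cn-o(n)$ of
chords lying in any given neighborhood $[x-\delta,x+\delta]$. Near $x\neq0$,
the chord measure of $\HH_+$ differs from that of a half-plane by a finite
measure, so the same is true there.

Next, for separated arcs $A,J,B,Z$ in cyclic order,
\begin{equation}\label{eq:tp}
m(A,B)\,m(J,Z)\le m(A,J)\,m(B,Z)\qquad\hbox{almost surely}.
\end{equation}
Indeed, by proposition \ref{prop:uncross} this holds in mean, up to $o(1)$,
after multiplying by any bounded nonnegative Lipschitz function of the four
masses. Let $A$ and $B$ be dyadic approximations to $[x-\delta,x-2^{-n}]$ and
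$[x+2^{-n},x+\delta]$, and let $J$ shrink to $x$. We get
$(cn-o(n))\,m(\{x\},Z)\le o(n)$, so $m(\{x\},Z)=0$. The fixed point $0$ carries
no mass by (\ref{eq:basic}).
\end{proof}

In particular, counts of crossings converge to the corresponding integrals
against $m\otimes m$, which we write $\iint_\times$.

\subsection{The loop equations}

A {\dfn statistic} is either a mass $m(A,B)$ as in lemma \ref{lem:half}, or
$w_g$ for an admissible $g$ supported in $(0,\infty)$. Each statistic $X$ is
the sum over chords of a kernel $\kappa$. Define
$$ \xi_tX=\iint_\times\big(1_{x_1<t<x_2}+1_{x_3<t<x_4}\big)
   (\kappa_{12}+\kappa_{34}-\kappa_{14}-\kappa_{23}),\qquad
   \xi_f=\int f'(t)\,\xi_t\,dt. $$
A {\dfn test function} is a smooth function of finitely many statistics, whose
derivatives grow at most polynomially. We extend $\xi_t$ to test functions by
the chain rule.

\begin{Proposition}\label{prop:loop}
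In either wedge, $Q_1(s)+Q_2(s)+Q_3(s)=\frac12$ almost surely, and
\begin{equation}\label{eq:loop}
\E[w_fG]=\E[\xi_fG]
\end{equation}
for admissible $f$ and test functions $G$. If a linear combination $X$ of
statistics vanishes almost surely, then so does $\xi_fX$.
\end{Proposition}

\begin{proof}
The first claim is lemma \ref{lem:half}, since the $Q_i$ are now functions of
$m$. An uncrossing changes each statistic by $O(1/v)$, so Taylor's formula
turns (\ref{eq:stein}) into (\ref{eq:loop}). The required domination was
noted in lemma \ref{lem:half} for $m(A,B)$, and is visible in (\ref{eq:Q})
below for $w_g$. For the last claim, apply (\ref{eq:loop}) to $XG$ to get
$\E[G\,\xi_fX]=0$.
\end{proof}

Call the positive end of a chord covering $0$ its {\dfn foot}. Define, for
$0<s<t$,
$$ \rho(ds)=m((-\infty,0),ds),\qquad u(t)-u(s)=\rho([s,t]),\qquad
   K(s,t)=m((0,s),(t,\infty)). $$
On the lattice, $w_g=\frac12\int g'(s)\,(K(s,s)-2\gamma u(s))\,ds$. Sort the
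crossings by their number of negative ends, and compare the two uncrossings.
For $t>0$ we find $\xi_tw_g=\frac12\int g'(s)\Q(s,t)\,ds$, where
\begin{equation}\label{eq:Q}
\begin{split}
\Q(s,t)={}&-2\iint_{\times,\ 0<x_1}(1_{12}+1_{34})(t)\ 1_{23}(s)\\
&+\iint_{\times,\ x_1<0<x_2}(1_{12}+1_{34})(t)\,
   \big((1-2\gamma)1_{34}-(1+2\gamma)1_{23}\big)(s)\\
&+\iint_{\times,\ x_2<0<x_3}1_{34}(t)\,
   \big((1+2\gamma)1_{34}(s)+4\gamma1_{s>x_4}\big).
\end{split}
\end{equation}
Here $1_{ij}$ is the indicator of $(x_i,x_j)$. By lemma \ref{lem:tails}, up to
errors that tend to $0$ in $L^2$ as $t/s\to\infty$,
\begin{equation}\label{eq:Qfar}
\Q(s,t)\approx0,\qquad
\Q(t,s)\approx(1-2\gamma)Q_2(t)-(1+2\gamma)Q_1(t)+4\gamma Q_3(s).
\end{equation}

The operator $\xi_0$ exchanges a foot with an end of a positive chord that
covers it. Explicitly,
\begin{equation}\label{eq:xi0}
\begin{split}
\xi_0K(s,t)&=\int_0^sK(x,t)\,\rho(dx)-\int_t^\infty K(s,y)\,\rho(dy),\\
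\xi_0\,\rho([s,t])&=(Q_1+Q_2)(t)-(Q_1+Q_2)(s).
\end{split}
\end{equation}
As $t\to s$, the first expression tends to $Q_2(s)-Q_1(s)$.

\section{Flatness}\label{sec:flat}

Write $q_i(s)=\E Q_i(s)$.

\begin{Proposition}\label{prop:flatH}
In every limit law $\HH$ is flat, and has $q_1=q_2=q_3=\frac16$.
\end{Proposition}

\begin{proof}
First assume flatness. In (\ref{eq:loop}) take $G=K(s,t)$, let $f$ tend to the
indicator of $(0,\infty)$, and let $t\to s$. This gives $q_1=q_2$. Reflection
in $s/2$ gives $q_1=q_3$. Their sum is $\frac12$.

In any limit law, translation invariance gives a spectral measure $S$ on
$\R\setminus0$ with $4\E w_f^2=\int|\widehat{f'}|^2\,dS$. It is finite by the
last claim of lemma \ref{lem:uv}. For an invariant law $S$ is dilation
invariant, hence zero. So invariant laws are flat.

For a general law, apply (\ref{eq:stein}) with $f$ the indicator of $[0,r]$
and $G=W_{[0,r]}$. The crossings that contribute are those with one chord
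covering $[0,r]$ and the other having one end in it. Each contributes $1$. So on
the lattice
$$ \E[W_{[0,r]}^2/v^2]=\E[Q_1(r)+Q_3(r)]. $$
Let $D(r)$ be a weak limit of this bounded function. Comparing the two
expressions for $\E w_f^2$, we have
$D(r)={\rm const}+\frac12\int(1-\cos kr)\,S(dk)$. So the logarithmic averages
of $D$ at $\infty$ and at $0$ differ by half the total mass of $S$. Both
averages are values of $q_1+q_3$ in ends of the law, so both are $\frac13$.
Hence $S=0$.
\end{proof}

So all of section \ref{sec:limits} applies to every limit law.

\begin{Proposition}\label{prop:flatQ}
In $\HH_+$, $w_f=0$ for every admissible $f$ supported in $(0,\infty)$.
\end{Proposition}

\begin{proof}
Now $\gamma=\frac14$. By (\ref{eq:loop}),
\begin{equation}\label{eq:cov}
\E[w_fw_g]=\tfrac12\iint f'(t)\,g'(s)\,\E\Q(s,t)\,ds\,dt.
\end{equation}
As $t\to s$, the first integral in (\ref{eq:Q}) approaches a half-plane count
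of type $Q_1$ or $Q_3$, whose mean is $\frac16$. So $\E\Q$ extends continuously
to the diagonal, with value $-\frac13+\frac12q_2+\frac32q_3$.

Since (\ref{eq:cov}) is symmetric in $f$ and $g$, the difference
$\E\Q(t,s)-\E\Q(s,t)$ has the form $\chi(t)-\chi(s)$. Apply this to three
points $s'\ll s\ll s''$, and use (\ref{eq:Qfar}). We get
$\frac12q_2-\frac32q_1+q_3=0$ at every $s$. As $q_1+q_2+q_3=\frac12$, there is
a function $e$ with
$$ q_1=\tfrac16-e,\qquad q_2=\tfrac16+5e,\qquad q_3=\tfrac16-4e. $$
Let $\Delta(s,t)$ be the limit of $4\E w_f^2$ as $f$ tends to the indicator of
$[s,t]$. Then $\sqrt\Delta$ is a pseudometric. Substituting in (\ref{eq:cov}),
\begin{equation}\label{eq:delta}
0\le\Delta(s,t)=e(s)-15\,e(t)+o(1)\qquad\hbox{as }t/s\to\infty.
\end{equation}

Suppose the law is invariant. In the variable $\log x$, the $w_f$ again have a
finite spectral measure, with no mass at $0$. So $w_f\to0$ for
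$f(x)=f_0(\log x/T)$ and $T\to\infty$, where $f_0$ is a bump function equal to
$1$ near $0$. As in the previous proof this gives $q_1=q_2$, so $e=0$.

In general, therefore, $e$ has logarithmic average $0$ at both $0$ and
$\infty$. Averaging (\ref{eq:delta}) over large $t$ gives $e\ge0$, and averaging
over small $s$ gives $e\le0$. So $\Delta(s,t)\to0$ as $t\to\infty$, for every
$s$. By the triangle inequality $\Delta=0$, and then $w_f=0$.
\end{proof}

\section{The Poisson kernel}\label{sec:poisson}

The goal of this section is

\begin{Theorem}\label{thm:poisson}
The chord measure of a wedge converges in probability to
$$ \frac{d\phi(x)\,d\phi(y)}{\pi\,(\phi(x)-\phi(y))^2},\qquad
   \phi(x)=x\ \hbox{ for }\HH,\qquad \phi(x)=x|x|\ \hbox{ for }\HH_+. $$
Moreover $v(L)\sim(\log L)/2\pi$.
\end{Theorem}

In each case $\phi$ is the boundary value of a conformal map onto $\HH$, so
this is the law of the endpoints of Brownian excursions. We must show that $m$
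has this form in every limit law. We run the argument twice, first for invariant
laws and then for all laws. So we may assume that {\em either the law is
invariant, or $m$ has the stated form in all its ends}.

\subsection{Translation invariance in the coordinate $u$}

\begin{Proposition}\label{prop:virial}
In either wedge, $u$ is a homeomorphism from $(0,\infty)$ onto $\R$. In the
coordinate $u$, the measure of chords with both ends positive is translation
invariant. In particular $\xi_0K=0$.
\end{Proposition}

\begin{proof}
By lemma \ref{lem:regular}, $u$ is continuous. It is onto $\R$: if $\rho$ were
finite near $0$ or $\infty$, then $Q_1+Q_2+Q_3$ would tend to $0$ there.

By flatness and proposition \ref{prop:loop}, $\xi_fw_g=0$ for $f,g$ supported
in $(0,\infty)$. Let $g'$ be the difference of two bumps, tending to $0$ and to
$\infty$. By (\ref{eq:Qfar}), $\int f'Q_3=0$. So $Q_3$ is constant in $s$, and
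so is $Q_1+Q_2$. By (\ref{eq:xi0}), $\xi_0$ annihilates all functions of
$\rho$. Flatness also gives $\E[\xi_0G]=0$ for test functions of $K$ and
$\rho$. Therefore
\begin{equation}\label{eq:inv}
\E[\xi_0G\mid\rho]=0.
\end{equation}

From here on we use $u$ as the coordinate, and consider only chords with both
ends positive. For $s\le t$ put
$$ M_{ij}(s,t)=\int_{x<s,\ y>t}\frac{(s-x)^i}{i!}\,\frac{(y-t)^j}{j!}\,
   m(dx,dy). $$
So $M_{00}=K$. On the diagonal $M_{10}+M_{01}=Q_1+Q_2\le\frac12$, which controls
the short chords. By (\ref{eq:basic}), the mass of chords spanning $n$ dyadic
scales decays exponentially in $n$, while the mass of feet under them is $O(n)$
in every $L^p$. So all the integrals and expectations below converge.

The $M_{ij}$ are iterated integrals of $K$ against $\rho$, so (\ref{eq:inv})
applies to polynomials in them. We have
$$ \partial_sM_{ij}=M_{i-1,j},\qquad \partial_tM_{ij}=-M_{i,j-1},\qquad
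   \xi_0M_{ij}=M_{i+1,j}-M_{i,j+1}. $$

On the diagonal, $M_{10}+M_{01}$ is constant. As in proposition
\ref{prop:loop}, so is its image $M_{20}-M_{02}$ under $\xi_0$; this holds
everywhere on the diagonal, by continuity. It is minus the derivative along
the diagonal of $M_{21}+M_{12}$, which is nonnegative on all of $\R$. So
$M_{21}+M_{12}$ is constant on the diagonal.

Now let
$$ \omega=(t-s)\big[(M_{20}^2-M_{11}^2)\,dt+(M_{02}^2-M_{11}^2)\,ds\big]
   +2M_{21}\,dM_{12}. $$
The rules above give
\begin{equation}\label{eq:virial}
(t-s)\,\xi_0\big(M_{10}^2-M_{01}^2\big)\,ds\wedge dt
=(M_{20}-M_{02})^2\,ds\wedge dt+d\omega.
\end{equation}
Fix $0<x_0<x_1$, and integrate over $u(x_0)\le s\le u(x_1)$, $t\ge s$. The left
side has mean zero by (\ref{eq:inv}). On the diagonal $\omega=-d(M_{21}^2)$. So
by Stokes' theorem
$$ \E\iint(M_{20}-M_{02})^2\,ds\,dt=\E J(x_0)-\E J(x_1), $$
where $J(x)$ is the integral of $\omega$ along the half-line $s=u(x)$, $t\ge s$,
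minus the value of $M_{21}^2$ at its start.

The functional $J$ commutes with dilations. So for an invariant law the right
side is zero. Otherwise, average logarithmically over $x_0\to0$ and
$x_1\to\infty$. By our assumption on the ends, the two averages have the same
limit. In both cases $M_{20}=M_{02}$.

This says $(\partial_t-\partial_s)(M_{12}-M_{21})=0$. Since $M_{12}-M_{21}$
tends to $0$ as $[s,t]$ grows, it vanishes. That is,
$(\partial_s+\partial_t)M_{22}=0$, which is translation invariance. Finally, $K$
is finite on intervals and infinite on points, by lemma \ref{lem:regular}. So
$u$ is strictly increasing.
\end{proof}

Let $p(r)$ be the mass, per unit of $u$, of positive chords whose length in the
coordinate $u$ exceeds $r$.

\begin{Lemma}\label{lem:functional}
Suppose $\xi_z\,m(A,B)=0$ for almost every $z>0$ and all intervals $A<B$ in
$(0,z)$. Then $p(r)=1/(e^{r/\sigma}-1)$ for some random $\sigma>0$.
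Equivalently, with $\phi=e^{u/\sigma}$,
$$ K(s,t)=-\sigma\log\big(1-\phi(s)/\phi(t)\big). $$
\end{Lemma}

\begin{proof}
The hypothesis says that for $s<t<z$,
$$ m(ds,(t,z))\;m(dt,(z,\infty))=m(ds,(z,\infty))\;m((-\infty,s),dt). $$
Put $r=u(t)-u(s)$ and $r'=u(z)-u(t)$. The feet have density $1$, so this reads
$$ \big(p(r)-p(r+r')\big)\,p(r')=p(r+r')\,\big(p(r)+1\big). $$
The monotone function $p$ is not identically zero. It is therefore positive,
and $1+1/p$ turns sums into products.
\end{proof}

\subsection{The half-plane}

By proposition \ref{prop:virial}, $\xi_0$ annihilates $m(A,B)$ when $A$ and $B$
lie to the right of $0$. Translating and reflecting, we get the hypothesis of
lemma \ref{lem:functional}. So for $J\subset J_0\subset(0,\infty)$, the mass in
lemma \ref{lem:regular} is
$$ N(J)=\sigma\log\big(|\phi(J_0)|/|\phi(J)|\big). $$

By Fatou's lemma, the average of $e^{2Z_J/\sigma}$ over generation $n$ is almost
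surely bounded along a subsequence. Since $\sum_J|\phi(J)|=|\phi(J_0)|$, the
averages of $(|\phi(J)|/|J|)^{\pm2}$ are bounded along it too. Hence $\phi$ is
absolutely continuous, and the logarithms of its difference quotients are
uniformly integrable along this subsequence. By lemma \ref{lem:uv},
$$ 0=w_f=-\frac\sigma2\int f'\log\phi'. $$
So $\phi$ is affine. By translation invariance this holds on every half-line,
and $m=\sigma\,dx\,dy/(x-y)^2$. For this measure
$$ Q_1=Q_2=Q_3=\sigma^2\int_0^1\frac{-\log x}{1-x}\,dx=\frac{\pi^2\sigma^2}6. $$
Their sum is $\frac12$, so $\sigma=1/\pi$.

The chords covering $0$ with length between $1$ and $\lambda$ now have mass
$(\log\lambda)/\pi$. By (\ref{eq:basic}), truncating by height instead of
length changes this by $O(1)$, uniformly in $\lambda$. So for large $L$,
$$ 2\big(v(\lambda L)-v(L)\big)=(\log\lambda)/\pi+O(1). $$
As $\lambda$ is arbitrary, $v(L)\sim(\log L)/2\pi$.

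\subsection{The quadrant}

The floor chords of $\HH_+$ are the positive chords of $\HH$ whose rays avoid
the imaginary axis. So by the half-plane case,
$$ K(s,t)=-\tfrac1\pi\log(t-s)+h(s,t), $$
where $h$ is continuous up to the diagonal. By proposition \ref{prop:flatQ} and
lemma \ref{lem:uv}, $h(s,s)-\frac12u(s)$ is constant.

By proposition \ref{prop:virial}, two short intervals with equal $u$-length
have equal $K$. If they are at $s$ and $s'$, the ratio of their Euclidean
lengths therefore tends to $e^{\pi(u(s)-u(s'))/2}$. So $ds/du$ is proportional
to $e^{\pi u/2}$. As $s\to0$ when $u\to-\infty$, we may normalize $u$ so that
$$ u(s)=\tfrac2\pi\log s. $$

In particular $K(\lambda s,\lambda t)=K(s,t)$. Apply $\xi_f$ to this relation,
using proposition \ref{prop:loop}, and let $\lambda\to\infty$. The left side
tends to $0$ by lemma \ref{lem:tails}. So $\xi_fK=0$ for all admissible $f$,
and hence $\xi_zK=0$ for almost all real $z$.

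For $z>0$, lemma \ref{lem:functional} applies, and $\sigma=1/\pi$ by the
behavior at the diagonal. This is the stated measure on the floor. By symmetry
it is also the measure on the vertical side.

For $z<0$, let $\beta(s)$ be the density of $m((-\infty,z),ds)$ with respect to
$\rho$. With $p=p(u(t)-u(s))$, the equation $\xi_zK=0$ reads
$$ \beta(s)\,\big(p+1-\beta(t)\big)=p\,\beta(t). $$
Its solutions are $\beta(s)=s^2/(s^2+c(z))$. By symmetry, the negative ends of
the chords covering $0$ have density $2/\pi|z|$. This forces
$c(z)=\lambda z^2$ for some random $\lambda>0$.

Now all of $m$ is dilation invariant, so the same argument gives $\xi_fG=0$ for
all test functions of the masses. By (\ref{eq:loop}), $w_f=0$ for every
admissible $f$. Take $f$ even, with $f(0)=1$. The contributions of the two
sides cancel, and the chords covering $0$ contribute $-(\log\lambda)/4\pi$. So
$\lambda=1$. This completes the proof of theorem \ref{thm:poisson}.\qed

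\section{From link patterns to curves}\label{sec:curves}

Theorem \ref{thm:poisson} applies to all translates, quarter turns and
reflections of the wedges. We now take subsequential limits jointly with the
chord measures of countably many strips and half-strips.

\begin{Lemma}\label{lem:ac}
The limit chord measure of a strip or half-strip has a density, which is
locally bounded away from the diagonal and the corners.
\end{Lemma}

\begin{proof}
Near a boundary point $x$ other than a corner, the measure is that of a
half-plane minus a finite measure. So there are small arcs $A,B$ on either side
of $x$ with $m(A,B)>0$, and $m(A,J)\le C|J|$ for $J$ near $x$. By
(\ref{eq:tp}), $m(J,Z)\le C|J|\,m(B,Z)$ for distant $Z$, with a random $C$.
Repeat the argument at the points of $Z$. The corners carry no mass by
(\ref{eq:basic}).
\end{proof}

\subsection{The Markov property}

Fix $\eta>0$, and cut $\HH$ into half-strips along the lines
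$x\in\eta{\mathbb Z}$. Their link patterns are independent. Fix one half-strip
$S$, and a compact set $Z$ in its left side and floor that avoids the corners.
A {\dfn piece} is a chord of $S$ from $Z$ to the right side.

Let $p$ be a bounded function of the curve followed backwards from the start of
a piece. Let $q$ be a bounded function of the curve followed forwards from its
end. Assume that they depend only on the successive points where the curve
meets the lines and the floor. Assume also that they vanish unless it reaches
the floor after traversing at most $k$ half-strips.

Put mass $1/v$, $p/v$, $q/v$ or $pq/v$ at the end of each piece. Let
$\nu_1,\nu_p,\nu_q,\nu_{pq}$ be the limit measures on the right side of $S$.
They have densities by lemma \ref{lem:ac}.

\begin{Proposition}\label{prop:markov}
There is a bounded function $\bar q$, not depending on $p$, such that
$\nu_{pq}(dz)=\bar q(z)\,\nu_p(dz)$.
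\end{Proposition}

\begin{proof}
Let $I$ be an interval of the right side. Among pairs of pieces ending in $I$,
let $\Delta(I)$ be the number of noncrossing pairs minus the number of crossing
pairs, divided by $v^2$.

Exchanging the ends of two such pieces is a bijection between link patterns
with a marked crossing pair and link patterns with a marked noncrossing pair.
By proposition \ref{prop:uncross}, it always changes the probability in the
same direction. So the sum of the absolute values of these changes, divided by
$v^2$, is $\E\Delta(I)$.

Exchanging the ends of $\alpha$ and $\alpha'$ turns $p(\alpha)q(\alpha)$ into
$p(\alpha)q(\alpha')$, unless one of the curves involved passes through
$\alpha$ or $\alpha'$ before reaching the floor. There are only $O(k)$ such
exceptions per piece. For the same reason an exchange alters each $\nu(I)$ by
$O(k/v)$, and it alters $\Delta(I)$ by $O(\nu_1(I)/v)$. So the comparison
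remains valid with any bounded nonnegative Lipschitz function of these
quantities as a weight. In the limit, almost surely,
$$ |\nu_{pq}(I)\,\nu_1(I)-\nu_p(I)\,\nu_q(I)|\le C\Delta(I). $$

Regard the density of $m$ as a function of the end $z$, with values in
$L^1(Z)$. If it were constant on $I$, exactly half the pairs would cross. So
$\Delta(I)=o(|I|^2)$ as $I$ shrinks to a Lebesgue point of this function.
Divide by $|I|^2$, and take $\bar q=d\nu_q/d\nu_1$.
\end{proof}

By (\ref{eq:basic}), the mass of chords traversing the half-strips within a
bounded region has bounded mean, and those that do so very near the floor have
small mass. So for rays from a bounded part of the floor, we may let
$k\to\infty$ and let $Z$ exhaust the left side and floor. The mirror image
statement holds for pieces ending on the left side.

\subsection{The skeleton of a ray}

The {\dfn skeleton} of a ray is the sequence $z_0,z_1,\ldots$, where $z_0$ is
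its start, and $z_{n+1}$ is its first point after $z_n$ that lies on the floor
or on a line $x\in\eta{\mathbb Z}$ not containing $z_n$. It stops on returning
to the floor. Give each skeleton mass $1/v$, discard those that meet no line,
and restrict $z_0$ to a compact set disjoint from the lines. By the remarks
just made, these measures are tight.

\begin{Proposition}\label{prop:skeleton}
The measure of skeletons converges in probability to the measure of skeletons
under $\N$.
\end{Proposition}

\begin{proof}
Let $g$ be continuous with compact support on the floor, and let $Pg$ be its
harmonic extension to $\HH$. Take $q$ to be the value of $g$ where the curve
reaches the floor. We claim that $\bar q=Pg$ almost everywhere on the right
side $x=a$ of $S$.

Let $p$ select the rays that start in a given interval far to the left, and
that meet the line $x=a$ for the first time at the end of the piece. Then
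$\nu_p$ is given by the chord measure of the quadrant $\{x<a,\,y>0\}$. The total
mass of $\nu_{pq}$ is given by the difference of the chord measures of $\HH$
and of this quadrant. By theorem \ref{thm:poisson}, both have their Brownian
values. So proposition \ref{prop:markov} gives
$$ \int(\bar q-Pg)\,d\nu_p=0. $$
Consider the bounded harmonic function on the quadrant that equals $\bar q-Pg$
on the vertical side and $0$ on the floor. We have shown that its normal
derivative vanishes on an interval of the floor. So it is zero, which proves
the claim.

Each skeleton point $z_n$ off the floor is the end of a piece, and
$z_0,\ldots,z_{n-1}$ are determined by the curve behind that piece. So in the
limit, given $z_0,\ldots,z_n$, the last point has the harmonic measure of $\HH$
from $z_n$. Hence $h(z_n)$, for $n\ge1$, is a martingale whenever $h$ is
harmonic on $\HH$ and continuous on $\overline\HH\cup\{\infty\}$.

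The conditional law of $z_{n+1}$ is carried by the boundary of the half-strip
of width $2\eta$ around $z_n$. In the coordinate $1/(z+i)$ this boundary is a
Jordan curve. By Walsh's theorem \cite{Wa}, harmonic polynomials are uniformly
dense in the continuous real functions on any Jordan curve. So the martingale
property determines this conditional law: it is harmonic measure. Thus from
$z_1$ onwards, the skeleton is that of a Brownian motion.

It remains to find the law of $z_1$. For starting points in a given interval
between two consecutive lines, let $\nu_\pm$ be the measures of $z_1$ on these
lines. Let $\mu_\pm$ be the measures of first visits to each line. Then
$$ \mu_+=\nu_++\nu_-P_+,\qquad \mu_-=\nu_-+\nu_+P_-, $$
where $P_\pm$ are the Brownian hitting kernels, killed on the floor. The
$\mu_\pm$ are Brownian by theorem \ref{thm:poisson}. The equations have only one
solution in finite measures, since $(P_+P_-)^n1\to0$ pointwise.
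\end{proof}

\subsection{The curves}

\begin{Theorem}\label{thm:main}
The measures $\frac{2\pi}{\log L}\sum_i\delta_{\gamma_i/L}$ converge to $\N$,
in the sense stated in the introduction.
\end{Theorem}

\begin{proof}
By theorem \ref{thm:poisson} we may replace $(\log L)/2\pi$ by $v$. It is
enough to treat Lipschitz $\Phi$. By (\ref{eq:basic}), we may discard the rays
that leave a large box, or that start very near one of the lines.

Fix $\delta>0$. A ray lies within $O(\delta+\eta)$ of the polygon through its
skeleton, unless it has a subarc of width at most $2\eta$ and height at least
$2\delta$. Such a subarc traverses a strip $\R\times[j\delta,(j+1)\delta]$, by
a chord whose ends differ horizontally by at most $2\eta$. By lemma
\ref{lem:ac}, the limit mass of such chords in the box tends to $0$ with
$\eta$. Brownian excursions are likewise approximated by their polygons.

So proposition \ref{prop:skeleton} gives convergence in probability, on letting
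$\eta$ and then $\delta$ tend to $0$. The moment bounds (\ref{eq:basic}) upgrade
this to convergence in $L^1$.
\end{proof}

\end{document}
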